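\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{reftheorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\p}{\partial}

\title[Conformal dimension below two and quasi-isometric rigidity]{Conformal dimension below two, branching, and quasi-isometric rigidity of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

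\begin{document}
\begin{abstract}
We prove that the quasisymmetries of a compact, annularly connected metric space of conformal dimension less than two are uniformly quasi-M\"obius. The proof uses branching at every scale to bound the energy of a function by a purely topological count.

It follows that a non-elementary hyperbolic group of conformal dimension less than two has a model space in which every quasi-isometry is close to an isometry if and only if it does not split over a finite or two-ended subgroup and is not virtually a surface group. The threshold two is sharp.

We show that this rigidity holds for random groups with $m$ generators and between $1$ and $m-2$ relators, and for right-angled Coxeter groups defined by inseparable trivalent graphs of girth at least six.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines which hyperbolic groups of conformal dimension less than two are quasi-isometrically rigid. Here a group is \emph{quasi-isometrically rigid} if it acts geometrically on a proper geodesic space $X$ such that every quasi-isometry $X\to X$ is at bounded distance from an isometry. We show that in this range of dimensions the only obstructions to rigidity are the evident ones, and we apply the result to two families:
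\begin{enumerate}[1. ]
\item Random groups with few relators.
\item Right-angled Coxeter groups defined by trivalent graphs.
\end{enumerate}

\subsection{Rigidity below dimension two}
Among hyperbolic groups, rigidity fails for real and complex hyperbolic lattices and for non-elementary groups that split over a finite or two-ended subgroup. It is a long-standing problem to decide which of the remaining groups are rigid; see \cite{Kle06}, \cite[Section 1.1]{BK13}, and \cite[Chapter 25]{DK}. The known positive answers rely on special geometry. They include quaternionic and octonionic lattices \cite{Pan89}, hyperbolic manifolds with totally geodesic boundary and certain amalgams of them \cite{BKM,Laf07}, and the topologically rigid groups of Kapovich and Kleiner \cite{KK00}.

When the boundary is the Menger curve, the principal result is the rigidity of Fuchsian buildings, due to Bourdon and Pajot \cite{BP00} and Xie \cite{Xie06}. It depends on a Loewner metric on the boundary. Bourdon and Kleiner \cite{BK13} proposed to reach further groups through a combinatorial Loewner property, but Anttila and Eriksson-Bique \cite{AEB} showed that for self-similar spaces this property need not produce a Loewner metric. Our main theorem assumes neither property.

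\begin{reftheorem*}[Theorem~\ref{thm:rigid}]
Let $G$ be a non-elementary hyperbolic group with $\Confdim(\p G)<2$. Then $G$ is quasi-isometrically rigid if and only if it does not split over a finite or two-ended subgroup and is not virtually a closed surface group. In that case the model $X$ can be taken to be a locally finite graph, and every finitely generated group quasi-isometric to $G$ acts geometrically on $X$.
\end{reftheorem*}

Closed hyperbolic $3$--manifold groups have conformal dimension two, have no such splittings, and are not rigid, so the bound is sharp. The theorem comes from a statement that involves no group.

\begin{reftheorem*}[Theorem~\ref{thm:uniform}]
Let $Z$ and $Z'$ be compact, annularly connected metric spaces of conformal dimension less than two. There is a single function $\eta$ such that every quasisymmetry $Z\to Z'$ is $\eta$--quasi-M\"obius.
\end{reftheorem*}

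The closest earlier results concern planar carpets, where such a conclusion follows from the uniformization theorem of Bonk \cite{Bon11} and the rigidity of Schottky sets of measure zero \cite{BKM}.

Our proof involves a form of branching, as does the method of Cashen, Dani, Schreve, and Stark \cite{CDSS}, which builds on Gromov's round trees and work of Mackay \cite{Mac10,Mac16}. They apply a local branching condition at every location and scale, and they convert the resulting multiplication of arcs in the boundary into a lower bound for conformal dimension. We use branching to bound a different quantity from below, namely the number of continua needed to cover the space if a given function is to be almost constant on each one. This number is unchanged by every homeomorphism, and we show that below dimension two it controls the energy of the function. Counts of a similar kind occur in work of Cheeger and Kleiner on Lipschitz light maps \cite{CK13}. The energy is the Besov energy of Bourdon and Pajot \cite{BP03}, which Bourdon \cite{Bou07} used to characterize quasi-M\"obius maps.

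\subsection{Random groups and Coxeter groups}
The rigidity problem is of particular interest for random groups; see \cite{Kle06,DK}. Fix $m$ and $k$, and choose $k$ relators independently and uniformly among the cyclically reduced words of length at most $\ell$ in $m$ generators. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to one as $\ell\to\infty$. Mackay \cite{Mac16} proved that the conformal dimension is a.a.s.\ $2+o(1)$, using round trees for the lower bound. We need to know on which side of two it lies.

\begin{reftheorem*}[Theorem~\ref{thm:random}]
If $1\leq k\leq m-2$, then a.a.s.\ a random group with $m$ generators and $k$ relators has conformal dimension less than two and is quasi-isometrically rigid.
\end{reftheorem*}

This includes generic one-relator groups on at least three generators. Combined with Mackay's estimate, it also shows that these random groups pass through infinitely many quasi-isometry classes as $\ell\to\infty$.

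\begin{reftheorem*}[Theorem~\ref{thm:racg}]
If $\Gamma$ is an inseparable trivalent graph of girth at least six, then the right-angled Coxeter group $W_\Gamma$ has conformal dimension less than two and is quasi-isometrically rigid.
\end{reftheorem*}

Bounds and Xie \cite{BX20} proved rigidity when $\Gamma$ is a thick generalized polygon, in which case the Davis complex is a Fuchsian building. Theorem~\ref{thm:rigid} also applies to Coxeter groups on a complete graph with at least four vertices and sufficiently large labels, by the upper bound in \cite[Corollary 8.1]{BK15}.

\subsection{Further questions}
The flexible examples of conformal dimension two mentioned above have sphere boundary. Our argument does not reach the following question when the conformal dimension is two or more.

\begin{question}
Is every hyperbolic group with Menger curve boundary quasi-isometrically rigid?
\end{question}

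We show that, modulo a finite normal subgroup, a rigid group as in Theorem~\ref{thm:rigid} is a uniform lattice in its quasi-isometry group. We do not compute the latter, which is uncountable for right-angled Fuchsian buildings. In particular, we do not settle the strongest form of rigidity for random groups.

\begin{question}
For the groups of Theorem~\ref{thm:random}, is every quasi-isometry at bounded distance from a left translation?
\end{question}

\section{Preliminaries}

Balls are open, and $\lambda B$ is the ball with the same center as $B$ and $\lambda$ times the radius. A \emph{continuum} is a nonempty compact connected set. The \emph{relative distance} of disjoint continua $E$ and $F$, each with more than one point, is
\[\Delta(E,F):=\frac{\dist(E,F)}{\min\{\diam E,\diam F\}}.\]

\subsection{Boundaries and conformal dimension}

\begin{defn}
The \emph{cross-ratio} of a quadruple $\bx=(x_1,x_2,x_3,x_4)$ of distinct points is
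\[[\bx]:=\frac{d(x_1,x_3)\,d(x_2,x_4)}{d(x_1,x_4)\,d(x_2,x_3)}.\]
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f$ between metric spaces is \emph{$\eta$--quasi-M\"obius} if $[f\bx]\leq\eta([\bx])$ for all $\bx$. It is a \emph{quasisymmetry} if, for some $\eta$, the inequality $d(x,y)\leq t\,d(x,z)$ implies $d(fx,fy)\leq\eta(t)\,d(fx,fz)$.
\end{defn}

We use the following standard facts; see \cite{Vai85,Hei01,DK}.

\begin{lemma}\label{lem:standard}\leavevmode
\begin{enumerate}[1. ]
\item A homeomorphism between compact metric spaces is a quasisymmetry if and only if it is quasi-M\"obius. If the spaces are connected, such a map is H\"older continuous.
\item Fix $\eta$ and $\epsilon>0$. The $\eta$--quasi-M\"obius homeomorphisms of a compact space that take some $\epsilon$--separated triple to an $\epsilon$--separated triple form a compact subset of the homeomorphism group.
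\item Suppose a non-elementary hyperbolic group acts geometrically on a proper geodesic space $X$, and give $\p X$ a visual metric. Quasi-isometries of $X$ induce quasisymmetries of $\p X$, and isometries induce $\eta$--quasi-M\"obius maps for a fixed $\eta$. Quasi-isometries with the same boundary map are at bounded distance from each other.
\end{enumerate}
\end{lemma}

\begin{defn}
A compact metric space $Z$ is \emph{Ahlfors $\alpha$--regular} if it has a Borel measure $\mu$ with $C^{-1}r^\alpha\leq\mu(B(x,r))\leq Cr^\alpha$ for all $x$ and $0<r\leq\diam Z$. The \emph{conformal dimension} $\Confdim(Z)$ is the infimum of those $\alpha$ for which $Z$ is quasisymmetric to an Ahlfors $\alpha$--regular space. The conformal dimension of a hyperbolic group is that of its boundary.
\end{defn}

For one-ended hyperbolic groups this agrees with the definition by Hausdorff dimension used in \cite{CDSS}; see \cite{EB24}.

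\subsection{Annular connectivity}

\begin{defn}\label{def:annular}
Let $L\geq1$. A compact metric space $Z$ with more than one point is \emph{$L$--annularly connected} if for all $p,x,y\in Z$ there is a continuum $K$ containing $x$ and $y$ such that every $z\in K$ satisfies
\[L^{-1}\min\{d(p,x),d(p,y)\}\leq d(p,z)\leq L\max\{d(p,x),d(p,y)\}.\]
We call $p$ the \emph{center}.
\end{defn}

Quasisymmetries preserve this property, with a change of constant. It is the condition that Mackay \cite{Mac10} uses to split one arc into two, and so it is the boundary counterpart of the branching condition of \cite{CDSS}. Mackay states it for connected spaces when $d(p,x)$ and $d(p,y)$ are within a factor of two. The general case follows by concatenating across dyadic annuli, and taking a closure if $p\in\{x,y\}$.

\begin{thm}[{\cite{Bow98}; \cite[proof of Corollary 1.2]{Mac10}}]\label{thm:annular}
Suppose a non-elementary hyperbolic group $G$ does not split over a finite or two-ended subgroup and is not virtually a closed surface group. Then $\p G$ is connected and has no local cut points. A hyperbolic group boundary with these two properties is annularly connected.
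\end{thm}

\section{Branching and a topological bound for energy}\label{sec:energy}

In this section $Z$ is $L$--annularly connected, has diameter one, and is Ahlfors $\alpha$--regular with $\alpha<2$ and measure $\mu$. We write $s\lesssim t$ if $s\leq Ct$ for a constant $C$ depending only on $L$, $\alpha$, and the regularity constant. Put $\Lambda:=20L^2$.

\subsection{Energy}
For $n\geq0$ let $V_n$ index a maximal $2^{-n}$--separated set $\{x_v\}$, and let $V$ be the disjoint union of the $V_n$. For $v\in V_n$ and $j\geq 0$ put
\[r_v:=2^{-n},\qquad B_v:=B(x_v,r_v),\qquad D_j(v):=\{w\in V_{n+j}\mid x_w\in2\Lambda B_v\}.\]
Regularity gives $|D_j(v)|\lesssim2^{j\alpha}$. It also shows that each $w$ lies in $D_j(v)$ for a number of $v$ that is bounded independently of $w$ and $j$.

\begin{defn}
Let $u\colon Z\to[0,1]$ be continuous, and let $u_v$ be its mean over $B_v$. The \emph{energy} of $u$ is
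\[\|u\|^2:=\sum_{v\in V}b(v)^2,\qquad\text{where}\quad b(v):=\frac1{\mu(4B_v)}\int_{4B_v}|u-u_v|\,d\mu.\]
For $\tau>0$ let $N_u(\tau)$ be the least number of continua in $Z$ that cover $\{0<u<1\}$ and on each of which $u$ oscillates by at most $\tau$. Define
\[\cT(u):=\sum_{i\geq0}4^{-i}N_u(2^{-i}).\]
\end{defn}

The quantity $\cT(u)$ does not involve the metric, so $\cT(u\circ f)=\cT(u)$ for every homeomorphism $f$. This section proves:

\begin{thm}\label{thm:energy}
If $u\colon Z\to[0,1]$ is continuous and $\|u\|<\infty$, then $\|u\|^2\lesssim\cT(u)$.
\end{thm}

Fix such a function $u$. Directly from the definition,
\begin{equation}\label{eq:step}
|u_w-u_v|\lesssim b(v)\qquad\text{if }B_w\subset4B_v\text{ and }r_w\geq r_v/2.
\end{equation}
We first show that large continua see the means of $u$. Let $a(v)$ be the supremum of $\dist(u_v,u(K))$ over all continua $K$ that meet $B_v$ and have diameter at least $r_v$.

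\begin{lemma}\label{lem:trace}
$\sum_v a(v)^2\lesssim\|u\|^2$.
\end{lemma}
\begin{proof}
Let $v\in V_n$, let $K$ be as above, and let $x\in K\cap B_v$. Being connected, $K$ contains points at every distance in $[0,r_v/2]$ from $x$. Given $j$, choose $y_i\in K$ with $d(x,y_i)=i2^{-j}r_v/2$ for $1\leq i\leq2^j$. For $0\leq h\leq j$ choose $w(i,h)\in V_{n+h}$ whose ball contains $y_i$. Then $w(i,h)\in D_h(v)$, and a ball of level $n+h$ contains at most $5\cdot2^{j-h}$ of the points $y_i$. By \eqref{eq:step} and the Cauchy--Schwarz inequality,
\[2^{-j}\sum_i|u_{w(i,j)}-u_v|\lesssim b(v)+\sum_{h<j}2^{-j}\sum_ib(w(i,h))\lesssim\sum_{h\geq0}2^{-h/2}\Bigl(\sum_{w\in D_h(v)}b(w)^2\Bigr)^{1/2}.\]
Uniform continuity gives $\max_i|u_{w(i,j)}-u(y_i)|\to0$ as $j\to\infty$. Hence the right side bounds $a(v)$, up to a constant. As a function of $v$, its $h$th term has $\ell^2$--norm $\lesssim2^{-h/2}\|u\|$. Now sum over $h$.
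\end{proof}

Put $e(v):=a(v)+b(v)$ and $e_j(v):=\bigl(\sum_{w\in D_j(v)}e(w)^2\bigr)^{1/2}$. Then, with constants independent of $j$,
\begin{equation}\label{eq:e}
\sum_ve(v)^2\lesssim\|u\|^2\qquad\text{and}\qquad\sum_ve_j(v)^2\lesssim\|u\|^2.
\end{equation}

\subsection{Branching and counting}
The first lemma is the branching step. It says that at every location and scale there is a route around any given point. It fails for the circle.

\begin{lemma}\label{lem:branch}
Let $v\in V_n$, $k\geq4$, and $p\in Z$. Put $\delta:=2^{-k}/(8L)$ and $W:=\{w\in V_{n+k}\mid B_w\cap4B_v\neq\emptyset\}$. There is a continuum $K\subset(\Lambda-1)B_v$ that meets $B_w$ for every $w\in W$ and satisfies $\diam K\geq2^{-k}r_v$ and $\dist(K,p)\geq2\delta r_v$.
\end{lemma}
\begin{proof}
Let $\rho:=2^{-k}r_v$. Since $Z$ is connected, each $B_w$ with $w\in W$ contains two points at distance $\rho/2$. One of them, $y_w$, satisfies $d(y_w,p)\geq\rho/4$. All the $y_w$ lie in $5B_v$. Join them pairwise using Definition~\ref{def:annular}, with the center chosen as follows, and let $K$ be the union.

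If $d(p,x_v)\geq6Lr_v$, use the center $x_v$. Then $K$ lies within $5Lr_v$ of $x_v$, so $\dist(K,p)\geq r_v$. Otherwise use the center $p$. Then $\dist(K,p)\geq\rho/(4L)=2\delta r_v$, and $K$ lies within $11L^2r_v$ of $p$, hence within $17L^2r_v$ of $x_v$.

Finally, $B_v$ contains two points at distance $r_v/2$, each within $2\rho$ of $K$. Thus $\diam K\geq r_v/2-4\rho\geq\rho$.
\end{proof}

The second lemma says that few levels of $u$ contain a large continuum. The decay of its last term is where we need $\alpha<2$.

\begin{lemma}\label{lem:levels}
Let $v\in V$, $\tau>0$, and $2^{-j}\leq\delta\leq1$. Let $\cL$ be the set of $s\in\tau\mathbb Z$ such that $\{|u-s|\leq\tau\}$ contains a continuum of diameter at least $\delta r_v$ that meets $\Lambda B_v$. Then
\[\tau|\cL|\lesssim\delta^{-1}\bigl(2^{j(\alpha-1)}\tau+2^{-j(1-\alpha/2)}e_j(v)\bigr).\]
\end{lemma}
\begin{proof}
Let $s\in\cL$, let $K$ be such a continuum, and let $x\in K\cap\Lambda B_v$. Since $K$ contains points at every distance in $[0,\delta r_v/2]$ from $x$, it meets $B_w$ for at least $\delta2^j/4$ elements $w\in D_j(v)$. For each of them $\diam K\geq r_w$, so $|u_w-s|\leq a(w)+\tau$. A given $w$ satisfies this inequality for at most $3+2a(w)/\tau$ elements $s\in\tau\mathbb Z$. Counting the pairs $(s,w)$ in two ways gives
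\[\tfrac14\delta2^j\tau|\cL|\leq\sum_{w\in D_j(v)}\bigl(3\tau+2a(w)\bigr)\lesssim2^{j\alpha}\tau+2^{j\alpha/2}e_j(v).\qedhere\]
\end{proof}

The third lemma is a metric version of the fact that a finite tree has fewer branch points than leaves. Given $0<\delta\leq1$, say that a finite set $P\subset Z$ \emph{branches at $v$} if $P\cap\Lambda B_v$ contains two points at distance at least $\delta r_v$.

\begin{lemma}\label{lem:count}
A finite set $P$ branches at no more than $C_\delta|P|$ elements of $V$, where $C_\delta$ is independent of $P$.
\end{lemma}
\begin{proof}
Choose nested sets $P_{-1}\subset P_0\subset\cdots$ with $P_i$ a maximal $2^{-i}$--separated subset of $P$. For $x\in P$ let $i(x)$ be the first index with $x\in P_{i(x)}$. Suppose $P$ branches at $v$, and let $i$ be least with $2^{-i}\leq\delta r_v/2$. Approximating the two given points by points of $P_i$, we find distinct $x,y\in P_i\cap(\Lambda+1)B_v$. Say $i(x)\geq i(y)$. Then
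\[\delta r_v/4<2^{-i}\leq2^{-i(x)}\leq d(x,y)\leq2(\Lambda+1)r_v.\]
Assign $v$ to $x$. For a given $x$ there are boundedly many possible values of $r_v$, and for each of these there are boundedly many $v$ with $x\in(\Lambda+1)B_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We may assume $\cT(u)<\infty$. Let $k\geq4$, let $\delta:=2^{-k}/(8L)$, and let $j$ satisfy $2^{-j}\leq\delta$. We fix $k$ and $j$ below. For each $\tau=2^{-i}$ take a cover realizing $N_u(\tau)$, and form a set $P_\tau$ by choosing one point from each of its continua.

Suppose $P_\tau$ does not branch at $v$. Then $P_\tau\cap\Lambda B_v\subset B(p,\delta r_v)$ for some $p$. Take $K$ and $W$ from Lemma~\ref{lem:branch}. Every point of $P_\tau$, whether inside or outside $\Lambda B_v$, is at distance at least $\delta r_v$ from $K$.

Let $I$ be the interval $u(K)$, and let $s\in\tau\mathbb Z$ be an interior point of $I$. Choose $x\in K$ with $u(x)=s$. Since $0<s<1$, the point $x$ lies in a continuum of the cover. That continuum lies in $\{|u-s|\leq\tau\}$, and it contains a point of $P_\tau$, so its diameter is at least $\delta r_v$. Thus $s$ belongs to the set $\cL$ of Lemma~\ref{lem:levels}. It follows that the length of $I$ satisfies
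\begin{equation}\label{eq:I}
|I|\leq\tau(|\cL|+1).
\end{equation}

For $w,w'\in W$ we have $|u_w-u_{w'}|\leq a(w)+|I|+a(w')$. So the mean of $|u(x)-u(y)|$ over $B_w\times B_{w'}$ is $\lesssim e(w)+|I|+e(w')$. These products cover $4B_v\times B_v$, and $W\subset D_k(v)$. Therefore
\[b(v)\lesssim2^{-2k\alpha}\sum_{w,w'\in W}\bigl(e(w)+|I|+e(w')\bigr)\lesssim|I|+2^{-k\alpha/2}e_k(v).\]
Together with \eqref{eq:I} and Lemma~\ref{lem:levels}, this shows that whenever $P_\tau$ does not branch at $v$,
\begin{equation}\label{eq:main}
b(v)\leq A\tau+R(v),\qquad R(v):=C\bigl(2^{-k\alpha/2}e_k(v)+2^k2^{-j(1-\alpha/2)}e_j(v)\bigr).
\end{equation}
Here $A\geq1$ depends on $k$ and $j$, the constant $C$ does not, and neither depends on $u$, $v$, or $\tau$. By \eqref{eq:e} we can choose first $k$ and then $j$, independently of $u$, so that $\sum_vR(v)^2\leq\|u\|^2/8$.

For each $v$ with $b(v)>0$ let $\tau(v)$ be the power of two with $2A\tau(v)\leq b(v)<4A\tau(v)$. Note that $\tau(v)\leq1$. If $P_{\tau(v)}$ does not branch at $v$, then \eqref{eq:main} gives $b(v)\leq2R(v)$. These $v$ contribute at most $\|u\|^2/2$ to the energy. By Lemma~\ref{lem:count}, at most $C_\delta N_u(\tau)$ of the remaining $v$ have $\tau(v)=\tau$. Hence
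\[\|u\|^2\leq\tfrac12\|u\|^2+16A^2C_\delta\,\cT(u).\]
Since $\|u\|$ is finite, the theorem follows.
\end{proof}

\section{Uniformity of quasisymmetries}

\begin{thm}\label{thm:uniform}
Let $Z$ and $Z'$ be compact, annularly connected metric spaces of conformal dimension less than two. There is a function $\eta$ such that every quasisymmetry $f\colon Z\to Z'$ is $\eta$--quasi-M\"obius.
\end{thm}

Composing with two fixed quasisymmetries does not affect the conclusion. We therefore assume in this section that $Z$ and $Z'$ are as in Section~\ref{sec:energy}, with the same $L$ and with dimensions $\alpha,\alpha'<2$. The distortion function of $f$ is used only in the following qualitative lemma.

\begin{lemma}\label{lem:finite}
If $f\colon Z\to Z'$ is a quasisymmetry and $\phi\colon Z'\to[0,1]$ is Lipschitz, then $\|\phi\circ f\|<\infty$.
\end{lemma}
\begin{proof}
Put $s_v:=\diam f(4B_v)$. It suffices to show $\sum_vs_v^2<\infty$. By quasisymmetry, there is $c>0$ such that $f(\frac12B_v)$ contains a ball of radius $cs_v$. These balls are disjoint for $v\in V_n$, so $\sum_{v\in V_n}s_v^{\alpha'}$ is bounded independently of $n$. Since $f$ is H\"older, $\max_{v\in V_n}s_v^{2-\alpha'}$ decays exponentially in $n$.
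\end{proof}

\begin{lemma}\label{lem:few}
For every $M$ there is $N_0$ with the following property. Let $E,F\subset Z$ be continua with $\Delta(E,F)\leq10$. Let $u_1,\dots,u_N\colon Z\to[0,1]$ be continuous functions that equal $1$ on $E$ and $0$ on $F$ and satisfy $\|u_i\|\leq M$. If the sets $\{0<u_i<1\}$ are pairwise disjoint, then $N<N_0$.
\end{lemma}
\begin{proof}
Let $r:=\min\{\diam E,\diam F\}$, and let $n_0$ be least with $2^{-n_0}\leq r$. Join $E$ to $F$ by a continuum $J$ of diameter at most $20Lr$. Let $\epsilon>0$ be a small constant and let $u=u_i$. By \eqref{eq:e} there is $n$ with $n_0\leq n\leq n_0+CM^2/\epsilon^2$ such that $e(v)\leq\epsilon$ for all $v\in V_n$.

Among the balls of level $n$ that meet $J$ there is a chain, with consecutive balls intersecting, from a ball meeting $E$ to a ball meeting $F$. By the definition of $a(v)$, the mean of $u$ is at least $1-\epsilon$ on the first ball and at most $\epsilon$ on the last. By \eqref{eq:step}, consecutive means differ by $\lesssim\epsilon$. So, if $\epsilon$ is small, some ball $B_v$ in the chain has $u_v\in[\frac13,\frac23]$. Then
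\[\mu\bigl(B_v\cap\{u=0\text{ or }u=1\}\bigr)\leq3\int_{B_v}|u-u_v|\,d\mu\lesssim\epsilon\,\mu(B_v).\]
For small $\epsilon$, more than half of the measure of $B_v$ therefore lies in $\{0<u_i<1\}$. Thus different $i$ give different $v$. The number of balls that meet $J$ and have level in the given range is bounded in terms of $M$ and the constants of $Z$.
\end{proof}

The next lemma is a standard comparison; see \cite{BK02}. It applies to both $Z$ and $Z'$.

\begin{lemma}\label{lem:cross}
If there are continua $E\ni x_1,x_3$ and $F\ni x_2,x_4$ with $\Delta(E,F)\geq10$, then $[\bx]<\frac12$. Conversely, for every $T$ there is $\epsilon>0$ such that if $[\bx]\leq\epsilon$, then there are such continua with $\Delta(E,F)\geq T$.
\end{lemma}
\begin{proof}
Write $d_{ij}:=d(x_i,x_j)$. The cross-ratio is unchanged when $(x_1,x_3)$ is exchanged with $(x_2,x_4)$. For the first claim we may thus assume $\diam E\leq\diam F$. The inequality $d_{24}\leq d_{23}+d_{13}+d_{14}$ then gives $[\bx]\leq\frac1{10}+\frac1{100}+\frac1{10}$.

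For the second, assume $r:=d_{13}\leq d_{24}$ and put $s:=\min\{d_{14},d_{23}\}$. Then $\max\{d_{14},d_{23}\}\leq s+2d_{24}$, so $[\bx]\geq r^2/(s(s+2r))$. Hence $s/r\geq\epsilon^{-1/2}-1$. Definition~\ref{def:annular} with center $x_1$ gives $E$ within distance $Lr$ of $x_1$ and $F$ at distance at least $(s-r)/L$ from $x_1$. Their relative distance is at least $T$ if $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
All constants in this proof are independent of $f$. For $z\in Z'$ and $0<r\leq1$ let
\[\phi_{z,r}(y):=\max\bigl\{0,\min\{1,\,2-d(z,y)/r\}\bigr\}.\]
For $\tau\leq1$, the ball $B(z,2r)$ is covered by at most $C\tau^{-\alpha'}$ balls of radius $\tau r/(2L)$. By Definition~\ref{def:annular}, each of them lies in a continuum of diameter at most $\tau r$, on which $\phi_{z,r}$ oscillates by at most $\tau$. Hence
\[\cT(\phi_{z,r}\circ f)=\cT(\phi_{z,r})\leq C\sum_{i\geq0}2^{-i(2-\alpha')}.\]
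By Lemma~\ref{lem:finite} and Theorem~\ref{thm:energy}, there is a constant $M$ with $\|\phi_{z,r}\circ f\|\leq M$ for all $z$, $r$, and $f$. Let $N_0$ be given by Lemma~\ref{lem:few}.

Suppose $E,F\subset Z$ are continua with $\Delta(fE,fF)\geq2^{N_0}$, say with $\rho:=\diam fE\leq\diam fF$. Choose $z\in fE$. The $N_0$ functions $u_i:=\phi_{z,2^{i-1}\rho}\circ f$, for $1\leq i\leq N_0$, equal $1$ on $E$ and $0$ on $F$, and the sets $\{0<u_i<1\}$ are disjoint. So $\Delta(E,F)>10$. The same argument applies to $f^{-1}$. By Lemma~\ref{lem:cross}, there is a constant $\epsilon\in(0,\frac12)$ such that if either of $[\bx]$ and $[f\bx]$ is at most $\epsilon$, then the other is less than $\frac12$. Exchanging $x_3$ and $x_4$ inverts the cross-ratio, so
\begin{equation}\label{eq:two}
[\bx]\leq\epsilon\implies[f\bx]\leq\tfrac12\qquad\text{and}\qquad[\bx]\leq2\implies[f\bx]\leq\epsilon^{-1}.
\end{equation}

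Finally, let $t:=[\bx]\neq1$ and $n\geq1$. Since $Z$ is connected, $d(x_1,\cdot)/d(x_2,\cdot)$ takes every positive value. So there are points $x_3=y_0,y_1,\dots,y_n=x_4$ with $[x_1,x_2,y_{i-1},y_i]=t^{1/n}$ for each $i$. The cross-ratios of the images of these $n$ quadruples have product $[f\bx]$. By \eqref{eq:two}, we get $[f\bx]\leq2^{-n}$ if $t\leq\epsilon^n$, and $[f\bx]\leq\epsilon^{-n}$ if $t\leq2^n$. These bounds and \eqref{eq:two} give a function $\eta$ that depends only on $\epsilon$.
\end{proof}

\section{Quasi-isometric rigidity}

\begin{thm}\label{thm:rigid}
Let $G$ be a non-elementary hyperbolic group with $\Confdim(\p G)<2$. The following are equivalent:
\begin{enumerate}[1. ]
\item $G$ does not split over a finite or two-ended subgroup and is not virtually a closed surface group.
\item $\p G$ is connected and has no local cut points.
\item There is a connected, locally finite graph $X$ on which every finitely generated group quasi-isometric to $G$ acts geometrically, and every quasi-isometry of $X$ is at bounded distance from an automorphism.
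\item $G$ is quasi-isometrically rigid.
\end{enumerate}
\end{thm}

To produce a graph we use the following structure theorem.

\begin{reftheorem*}[{\cite[Section 5]{CCMT}}]
A non-amenable hyperbolic locally compact group has a maximal compact normal subgroup. The quotient by it is either totally disconnected or a virtually connected simple Lie group of rank one.
\end{reftheorem*}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Theorem~\ref{thm:annular} gives (1)$\Rightarrow$(2), and (3)$\Rightarrow$(4) is immediate.

(2)$\Rightarrow$(3). Let $H$ be the group of all quasisymmetries of $Z:=\p G$, with the uniform topology. By Theorems~\ref{thm:annular} and~\ref{thm:uniform} and Lemma~\ref{lem:standard}, the group $H$ is locally compact and acts properly on the space of distinct triples of $Z$. The action of $G$ on this space is properly discontinuous and cocompact. So $G\to H$ has finite kernel and discrete cocompact image. In particular, $H$ is compactly generated, hyperbolic, and non-amenable, and its boundary is identified with $Z$.

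The action of $H$ on its boundary is the given action on $Z$. To see this, recall that if $\theta_n$ is a sequence in a compact set of triples, then $g_n\in G$ converges to $\xi\in Z$ exactly when every neighborhood of $\xi$ eventually contains two points of $g_n\theta_n$. Suppose $g_n\to\xi$ and $h\in H$. Write $hg_n=g_n'c_n$ with $g_n'\in G$ and $c_n$ in a compact subset of $H$. Applying both sides to a fixed triple shows $g_n'\to h(\xi)$.

A compact normal subgroup of $H$ moves the points of $H$ a bounded distance. It therefore acts trivially on $Z$, and so is trivial. Also, $Z$ is not a sphere, because the circle has local cut points and higher spheres have conformal dimension at least two. By the structure theorem, $H$ is totally disconnected. Hence it acts vertex-transitively, with compact open stabilizers, on a connected, locally finite graph $X$ \cite{KM08}. The group $G$ acts geometrically on $X$.

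A quasi-isometry of $X$ induces an element $h\in H$ on the boundary, and is at bounded distance from the automorphism $h$ by Lemma~\ref{lem:standard}. If $G'$ is quasi-isometric to $G$, then a quasisymmetry $\p G'\to Z$ gives a homomorphism $G'\to H$ that is properly discontinuous and cocompact on triples. Thus $G'$ also acts geometrically on $X$.

(4)$\Rightarrow$(1). This direction is well known and does not use the dimension. By Lemma~\ref{lem:standard}, if $G$ is rigid then its quasi-isometries induce uniformly quasi-M\"obius maps. Consequently, no sequence of these maps fixes three given points while bringing two other given points arbitrarily close together. We exhibit such a sequence whenever (1) fails. If $G$ is virtually a closed surface group, use diffeomorphisms of the circle.

Suppose $G$ has infinitely many ends. Let $Y\subset G$ be infinite, with infinite complement and finite edge boundary in a Cayley graph. Its limit set $U$ is a nonempty proper clopen subset of $\p G$. Choose $c\in G$ of infinite order with both fixed points outside $U$. For large $n$ the sets $Y$ and $c^nY$ are disjoint. The bijection that exchanges them by $c^{\pm n}$ and fixes the rest of $G$ is a quasi-isometry. The boundary maps shrink $U$ to a point and eventually fix three given points.

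Suppose $G$ splits over a two-ended subgroup $C$. Take an edge of the Bass--Serre tree with stabilizer $C$ and an endpoint $o$. Let $Y$ be the set of $g$ such that $go$ lies on a chosen side of the edge. Then $Y$ is $C$--invariant, and its edge boundary lies in a bounded neighborhood of $C$. An element $c\in C$ of infinite order has finitely many conjugates in $C$, so it moves the points of this neighborhood a bounded distance. Hence the map equal to $c$ on $Y$ and to the identity elsewhere is a quasi-isometry. Both $Y$ and its complement are $C$--invariant and contain points arbitrarily far from $C$, so each has infinitely many limit points outside $\p C$. The powers of this quasi-isometry give the required sequence.
\end{proof}

\section{Examples of groups with conformal dimension less than two}

The upper bounds in this section come from functions that spread a jump across an edge over successive layers of cells, in the order in which a round tree would grow. This way of building $\ell^p$--cocycles is due to Bourdon and Kleiner \cite{BK15}, and Mackay \cite{Mac16} adapted it to small cancellation groups. Our task is to make the $\ell^2$--energy contract strictly. We write $|g|$ for word length and $du$ for the differences of a function $u$ along the edges of a Cayley graph.

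\begin{thm}[{\cite[Theorem 3.8]{BK15}}]\label{thm:BK}
Let $G$ be a one-ended hyperbolic group and let $p\geq 1$. Suppose that any two points of $\p G$ are distinguished by a continuous function $u$ on $G\cup\p G$ with $du\in\ell^p$. Then $\Confdim(\p G)\leq p$.
\end{thm}

\begin{defn}
A \emph{descent rule} assigns to each $g\neq1$ a probability measure $\pi_g$ on $\{g'\in G\mid |g'|<|g|,\ d(g,g')\leq D\}$, where $D$ is a constant. A function $u$ \emph{obeys} the rule at $g$ if $u(g)=\int u\,d\pi_g$. The rule is \emph{contracting} if there is $\sigma<1$ such that, for every $u$ obeying it outside a finite set, the sum of $|du|^2$ over the edges at distance $n$ from $1$ is $O(\sigma^n)$.
\end{defn}

\begin{lemma}\label{lem:rule}
A one-ended hyperbolic group with a contracting descent rule has conformal dimension less than two.
\end{lemma}
\begin{proof}
Let $u$ obey the rule outside a finite set. Since $|du|$ decays exponentially, $u$ extends continuously to the boundary. Spheres grow at most exponentially, so H\"older's inequality gives $du\in\ell^p$ for some $p<2$ that is independent of $u$.

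A sequence from $g$ to $1$ with strictly decreasing word lengths and steps of size at most $D$ is a uniform quasigeodesic. So there is $R$ such that, for $n\leq|g|$, its first term of length at most $n$ lies within $R$ of the $n$th vertex of any geodesic from $1$ to $g$. Let $\gamma$ and $\gamma'$ be rays from $1$ to distinct boundary points, and choose $n$ with $d(\gamma(n),\gamma'(n))>2R$. On $\{|g|\leq n\}$ let $u$ be $1$ within distance $R$ of $\gamma(n)$ and $0$ elsewhere. Extend $u$ by the rule. Then $u(\gamma(i))=1$ and $u(\gamma'(i))=0$ for all $i\geq n$. Apply Theorem~\ref{thm:BK}.
\end{proof}

\subsection{Right-angled Coxeter groups}
For a finite simplicial graph $\Gamma$, the group $W_\Gamma$ is generated by one involution for each vertex, with the relations that adjacent vertices commute. A triangle-free graph is \emph{inseparable} if it is connected and is not separated by a vertex, an edge, a pair of vertices, or a path of length two.

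\begin{thm}\label{thm:racg}
If $\Gamma$ is an inseparable trivalent graph of girth at least six, then $\Confdim(\p W_\Gamma)<2$ and $W_\Gamma$ is quasi-isometrically rigid.
\end{thm}

Connected graphs with $(2,m)$--branching are inseparable \cite[Section 4]{CDSS}. For instance, the theorem applies to the Pappus graph \cite[Section 6]{CDSS}, which is not a generalized polygon.

\begin{proof}
The group is hyperbolic because $\Gamma$ has no squares. Inseparability rules out splittings over finite and two-ended subgroups \cite{MT09}, and $W_\Gamma$ is not virtually a surface group because $\Gamma$ is not a cycle. By Theorem~\ref{thm:rigid} and Lemma~\ref{lem:rule}, it suffices to find a contracting descent rule.

For $x\neq1$, the set $S_0(x)$ of generators $s$ with $|xs|<|x|$ spans a vertex or an edge of $\Gamma$. For $s\notin S_0(x)$ we have $S_0(xs)=\{s\}\cup(S_0(x)\cap\Lk(s))$. Let $S_i(x)$ be the set of vertices of $\Gamma$ at distance $i$ from $S_0(x)$. By the girth condition, no two vertices of $S_1(x)$ are adjacent, and each vertex of $S_2(x)$ has exactly one neighbor in $S_1(x)$. Use the following rule:
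\begin{enumerate}[1. ]
\item If $|S_0(g)|=2$, then $u(g)$ is the average of $u$ over the two shorter neighbors of $g$.
\item If $g=xt$ with $t\in S_2(x)$, and $s\in S_1(x)$ is adjacent to $t$, then $u(g)=\frac45u(x)+\frac15u(xs)$, where $u(xs)$ is expanded by the first case.
\item Otherwise $u(g)$ is the value of $u$ at the unique shorter neighbor of $g$.
\end{enumerate}
Put $\delta_x(s):=u(xs)-u(x)$ and $E_n:=\sum_{|x|=n}\sum_{s\in S_1(x)}\delta_x(s)^2$. For large $n$, the sum of $|du|^2$ over edges between lengths $n$ and $n+1$ is at most $(1+\frac2{25})E_n$.

The edges counted by $E_{n+1}$ are the two upper edges of the squares $x,xs,xt,xst$, where $|x|=n$ and $\{s,t\}$ is an edge of $\Gamma$ disjoint from $S_0(x)$. Such a square contributes $\frac12(\delta_x(s)-\delta_x(t))^2$. A vertex $s\in S_1(x)$ lies on two of these edges of $\Gamma$, and together they contribute $\frac{16}{25}\delta_x(s)^2$. An edge $\{t,t'\}$ that also avoids $S_1(x)$ contributes at most $\delta_x(t)^2+\delta_x(t')^2$, and only endpoints in $S_2(x)$ give nonzero terms. Each $s\in S_1(x)$ has two neighbors in $S_2(x)$, and each of those lies on two such edges. So these edges contribute at most $\frac4{25}\sum_{s\in S_1(x)}\delta_x(s)^2$. Hence $E_{n+1}\leq\frac45E_n$ for large $n$.
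\end{proof}

\subsection{Small cancellation groups}
Consider a finite presentation whose relators are cyclically reduced and are not proper powers. Suppose all pieces have length at most $P\geq1$ and all relators have length at least $100P$. A \emph{cell} is a cycle in the Cayley graph labeled by a relator. By small cancellation theory \cite{Str90,MW02}, the group is hyperbolic, cells are embedded, and two distinct cells that meet do so in a path of length at most $P$. We write $|F|$ for the length of a cell or path $F$.

\begin{prop}\label{prop:sc}
Suppose the group $G$ given by such a presentation is one-ended and that every cell $F$ satisfies
\begin{equation}\label{eq:sc}
\sum_{F'\neq F}|F\cap F'|^2<(|F|-22P)^2.
\end{equation}
Then $\Confdim(\p G)<2$.
\end{prop}
\begin{proof}
Regard the Cayley graph as a metric graph, and call the distance from $1$ the \emph{height}. A simple geodesic bigon bounds a single cell or a ladder of cells, in which each end cell contains a corner of the bigon and meets the rest of the ladder in one piece \cite{Str90,MW02}. We use the following consequence.
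\begin{itemize}
\item[($*$)] If two geodesics from a point $z$ to $1$ leave $z$ in different directions, then some cell $C$ contains an initial segment of each, of length at least $|C|/2-P\geq49P$.
\end{itemize}

\emph{Step 1. Every cell $F$ has a point $z_F$, its top, from which the height decreases along $F$ for a distance of at least $|F|/2-P$ in both directions.}
Fix a geodesic to $1$ from each local minimum of the height on $F$. From a local maximum $z$, descend along $F$ to the two adjacent minima and continue along the fixed geodesics. Let $C_z$ be the cell given by ($*$). If $C_z=F$ for some $z$, we are done. Otherwise every monotone arc of $F$ has length at most $P$. Take consecutive maxima $z\neq z'$, with a minimum $y$ between them. Both $C_z$ and $C_{z'}$ contain the first $48P$ of the geodesic from $y$, so they are equal. This cell contains three directions at $y$, which is impossible.

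The top is the unique highest point of its cell. By ($*$), every point with two descending directions is the top of a cell.

\emph{Step 2. If $y\in F$ is less than $|F|/2-2P$ from $z_F$ along $F$, then every descending direction at $y$ lies in $F$.}
Some geodesic from $y$ to $1$ follows $F$ for more than $P$. If another left $F$ at once, then ($*$) would give a cell other than $F$ sharing a path of length more than $P$ with $F$.

Let the \emph{upper arc} $U_F$ be the union of the edges of $F$ that lie within $|F|/2-10P$ of $z_F$ along $F$. Its ends have equal height, and $|U_F|\geq|F|-22P$. By Step 2, every geodesic from a point of $U_F$ to $1$ follows $F$ for at least $8P$.

\emph{Step 3. The upper arcs of distinct cells are more than $6P$ apart.}
Suppose a geodesic segment of length at most $6P$ joins $U_F$ to $U_{F'}$. We show $F=F'$. Interior local maxima of the height on the segment are tops, so they lie in upper arcs. After subdividing at them, we may assume there are none. Descend from both endpoints to the lowest point of the segment, and continue along a common geodesic to $1$. The first $2P$ of this common geodesic lies in both cells, so $F=F'$.

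\emph{Step 4. For each cell $F$ there is at most one cell $F'\neq F$ with $F\cap U_{F'}\neq\emptyset$.}
Let $y\in F\cap U_{F'}$. Then $y$ is at least $|F|/2-3P$ from $z_F$ along $F$, since otherwise a geodesic from $y$ to $1$ would follow both cells for more than $P$. So all such points $y$ lie in one arc of length $6P$, and Step 3 applies.

Call $F'$ the \emph{parent} of $F$. The point $y$ is at least $|F|/2-6P$ lower than $z_F$, so the ends of $U_{F'}$ are lower than the ends of $U_F$. Thus every chain of successive parents is finite.

\emph{Step 5. The descent rule.}
At an interior vertex of an upper arc, let $u$ be given by linear interpolation between the two ends of the arc. Any other vertex $g\neq1$ has a unique lower neighbor, and we let $u(g)$ be the value there. Suppose $u$ obeys this rule outside a finite set. Let $t_F$ be the absolute difference of $u$ between the ends of $U_F$.

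An edge that lies in no upper arc contains no top. It is therefore the unique descending edge at its higher endpoint, and by Step 2 that endpoint is not interior to an upper arc. So, with finitely many exceptions, $du=0$ on such edges and $|du|=t_F/|U_F|$ on the edges of $U_F$. Now sum $du$ around a cell $F$. For all $F$ outside a finite set $\mathcal E$, we get $t_F=0$ if $F$ has no parent, and
\[t_F\leq\frac{|F\cap F'|}{|U_{F'}|}\,t_{F'}\]
if $F$ has parent $F'$. There are finitely many orbits of cells. So \eqref{eq:sc} gives $\theta<1$ such that the sum of $t_F^2$ over the children $F\notin\mathcal E$ of any cell $F'$ is at most $\theta t_{F'}^2$.

Every cell with $t_F\neq0$ reaches $\mathcal E$ by passing repeatedly to parents. The sum of $t_F^2$ over the cells that first reach it after $i$ steps is $O(\theta^i)$. These cells have height at most $i\ell+O(1)$, where $\ell$ is the length of the longest relator. Hence the rule is contracting with $\sigma=\theta^{1/\ell}$, and Lemma~\ref{lem:rule} applies.
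\end{proof}

\subsection{Random groups}

\begin{thm}\label{thm:random}
If $1\leq k\leq m-2$, then a.a.s.\ a random group $G$ with $m$ generators and $k$ relators satisfies $\Confdim(\p G)<2$ and is quasi-isometrically rigid.
\end{thm}
\begin{proof}
The following are known to hold a.a.s.\ \cite{Cha95,Mac12}. The relators have length $(1-o(1))\ell$. The cyclic permutations of the relators and their inverses are all distinct. Pieces have length at most $P:=\lceil C\log\ell\rceil$, for a constant $C$. The boundary is the Menger curve, so it is connected and has no local cut points. By Theorem~\ref{thm:rigid} and Proposition~\ref{prop:sc}, it remains to verify \eqref{eq:sc}.

Let $F$ be a cell labeled by the relator $r$. Let $M_i$ count the pairs consisting of a cyclic permutation of $r$ and a different cyclic permutation of a relator or its inverse with the same first $i$ letters. Equivalently, $M_i$ counts the pairs consisting of a subpath of $F$ of length $i$ and another cell containing it. A path of length $j$ has $j$ subpaths of length one and $\binom j2$ longer subpaths, so
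\[\sum_{F'\neq F}|F\cap F'|^2=M_1+2\sum_{i=2}^PM_i.\]

Condition on the lengths of the relators. Each relator is then a non-backtracking random word conditioned to be cyclically reduced, an event whose probability is bounded below. For fixed $i$, the law of large numbers for Markov chains shows that each of the $2m(2m-1)^{i-1}$ reduced words of length $i$ has asymptotically the same frequency in each relator. Therefore, in probability,
\[\frac{M_i}{\ell^2}\longrightarrow\frac km(2m-1)^{1-i}.\]
For the tail, let $i\leq P$. There are $O(\ell P)$ pairs of positions for which the two subwords of length $i$ overlap, or one of them wraps around the end of its relator. For any other pair, reveal the letters in order. Each letter of the later subword has conditional probability at most $1/(2m-1)$ of matching, so the subwords agree with probability $O((2m-1)^{-i})$. The expectation of $\ell^{-2}\sum_{I<i\leq P}M_i$ is thus $O((2m-1)^{-I})+O(P^2/\ell)$. Using Markov's inequality and letting $I\to\infty$, we conclude that, in probability,
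\[\frac1{\ell^2}\sum_{F'\neq F}|F\cap F'|^2\longrightarrow\frac km\Bigl(1+\frac2{2m-2}\Bigr)=\frac k{m-1}<1.\]
Since $(|F|-22P)^2/\ell^2\to1$ and there are only $k$ orbits of cells, \eqref{eq:sc} holds a.a.s.
\end{proof}

\end{document}
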